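\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\cN}{\mathcal N}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\eps}{\varepsilon}

\title[Spectra under nonnegative Ricci curvature]{The spectra of manifolds with nonnegative Ricci curvature, up to bounded factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which sequences are, up to bounded factors, the Laplace spectra of closed manifolds with nonnegative Ricci curvature and bounded dimension. We prove the universal inequality
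$\lambda_j\geq c(n)\min\{j^2\lambda_1,(j/k)\lambda_k\}$ for $j\leq k$, and we show that it completes the classical inequalities of Cheng and Gromov. Every sequence obeying the three inequalities is realized, to any length and with uniform constants, by metrics of positive Ricci curvature on a fixed sphere. As an application, we find all the orders of growth of the eigenvalue counting functions of compact $\RCD(K,N)$ spaces, and all their Weyl laws of power-logarithmic type.
\end{abstract}

\maketitle

{\small\noindent{\bf Keywords:} inverse spectral problem, universal inequalities, Ricci curvature, $\RCD$ spaces, packing numbers, heat kernels, Weyl's law}

\section*{Introduction}

Our subject is the inverse eigenvalue problem for the Laplacian under a lower bound on the Ricci curvature. Deciding which sequences are spectra of closed Riemannian manifolds is one of the basic problems of spectral geometry (see \cite[Chapter 9]{Be}). Without curvature conditions, the case of finite sequences was settled by Colin de Verdi\`ere \cite{CdV}: on any closed connected manifold of dimension at least three, any numbers $0<a_1\leq\dots\leq a_m$ are the first $m$ nonzero eigenvalues of some metric. Lohkamp \cite{Lo} showed that the metric can be chosen with negative Ricci curvature.

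Under a \emph{lower} Ricci bound the eigenvalues constrain each other. To our knowledge the full set of constraints has not been determined, even when multiplicative constants are disregarded. The classical ones are as follows. We write $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ for the spectrum, and all our manifolds are connected.

\begin{thm}\label{classical}
There is a constant $C=C(n)$ such that, on every closed $n$-manifold with $\Ric\geq0$ and for all $1\leq j\leq k$,
\begin{align}
\lambda_k&\leq C\,k^2\lambda_1,\label{I1}\\
\lambda_k&\geq C^{-1}(k/j)^{2/\nu}\lambda_j,\label{I2}
\end{align}
where $\nu=n$.
\end{thm}

The first inequality combines the upper bound of Cheng \cite{Ch} with the lower bound of Li and Yau \cite{LY}. The second follows from Gromov's comparison between eigenvalues and packing radii \cite[Appendix C]{Gr}. For later developments, see \cite{HKP}, and see \cite{FS,Liu} for bounds on $\lambda_k/\lambda_1$ which do not depend on the dimension.

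These two inequalities leave much more room than the familiar examples fill. Let $\cN(\lambda)$ be the number of eigenvalues not exceeding $\lambda$. On a rectangular flat torus with sides $\ell_i$, the function $\cN(\lambda)$ is comparable to $\prod_i\max\{1,\ell_i\sqrt\lambda\}$. Its exponent of growth with respect to $\sqrt\lambda$ is thus an integer, which can only increase with $\lambda$.

\medskip

Further information comes from measured Gromov--Hausdorff limits of manifolds with Ricci curvature bounded below (Ricci limit spaces), and from the larger class of $\RCD(K,N)$ spaces. A limit space of Hausdorff dimension less than two is a one-dimensional manifold or a point, by Honda \cite{Ho}; see Kitabeppu and Lakzian \cite{KL} for $\RCD$ spaces. Weyl's law holds in its usual form under an integrability condition \cite{AHT,ZZ}, and always in dimension one \cite{IKY}. On the other hand, starting from the examples of Pan and Wei \cite{PW}, Dai, Honda, Pan and Wei \cite{DHPW} found compact limit spaces with $\cN(\lambda)\sim c\lambda^\alpha$ for any given $\alpha>1$, and one with $\cN(\lambda)\sim c\lambda\log\lambda$. Some non-classical behaviours are therefore possible and others are not. We address the following problem.

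\medskip

{\it Which sequences are, up to bounded factors, the spectra of closed manifolds with nonnegative Ricci curvature and bounded dimension?}

\medskip

The first half of the answer is that there is a third constraint.

\begin{thm}\label{main1}
There is a constant $C=C(n)$ such that, on every closed $n$-manifold with $\Ric\geq0$ and for all $1\leq j\leq k$,
\begin{equation}\label{I3}
\lambda_j\geq C^{-1}\min\Big\{j^2\lambda_1,\ \frac jk\,\lambda_k\Big\}.
\end{equation}
The same holds on every compact $\RCD(K,N)$ space $X$, with a constant depending only on $N$ and on a lower bound for $K\diam(X)^2$.
\end{thm}

Thus, as soon as $\lambda_j$ is much smaller than $j^2\lambda_1$, the quotient $\lambda_k/k$ can never again exceed a fixed multiple of $\lambda_j/j$. The second half of the answer is that there is no fourth constraint. Call a nondecreasing sequence $(a_k)_{k\geq1}$ of positive numbers \emph{$(C_0,\nu)$-admissible}, where $C_0\geq1$ and $\nu\geq2$, if it satisfies \eqref{I1}, \eqref{I2} and \eqref{I3} with $C=C_0$.

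\begin{thm}\label{main2}
For a nondecreasing sequence $(a_k)_{k\geq1}$ of positive numbers, the following are equivalent.
\begin{itemize}
\item[(i)] The sequence is $(C_0,\nu)$-admissible for some $C_0$ and $\nu$.
\item[(ii)] There are $n$ and $C_1$ such that, for every $m$, some closed $n$-manifold with $\Ric\geq0$ satisfies
$$C_1^{-1}a_k\leq\lambda_k\leq C_1a_k,\qquad 1\leq k\leq m.$$
\item[(iii)] There are a compact $\RCD(K,N)$ space, with $K\in\R$ and $N<\infty$, and a constant $C_1$ such that these inequalities hold for all $k\geq1$.
\end{itemize}
If {\rm(i)} holds, then $C_1$ can be chosen to depend only on $C_0$ and $\nu$. In {\rm(ii)} one can take metrics with $\Ric>0$ on the sphere of dimension $n=\lceil4(\nu+4)^2\rceil$, and in {\rm(iii)} a Ricci limit space of essential dimension at most two.
\end{thm}

In terms of the exponent of growth of $\cN$, the picture is the following. The exponent may equal $1$ on an initial range of frequencies. After that it may take any values in a bounded subinterval of $[2,\infty)$, in any order, and it may go down as well as up. The equivalence of (ii) and (iii) also shows that a negative lower bound on the curvature produces no further sequences.

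The pure powers $a_k=k^\gamma$ with $1<\gamma<2$ could already be excluded from \cite{Ho,KL} by a compactness argument. What is new in \eqref{I3} is that it compares any two frequencies, uniformly and with no loss in the exponent. No such loss can be afforded if the converse is to hold. We also point out the limits of Theorem \ref{main2}. It prescribes eigenvalues up to a bounded factor and not exactly. Moreover the dimension in (ii) is larger than $\nu$, and we do not describe the spectra which occur in one given dimension.

\medskip

In Section \ref{S4} we apply these results to Weyl's law, and obtain the following extension of the examples of \cite{DHPW}.

\begin{thm}\label{main3}
A function $F:[1,\infty)\to(0,\infty)$ is comparable to the counting function of a compact $\RCD(K,N)$ space, for some $K\in\R$ and $N<\infty$, if and only if it is comparable either to $\sqrt\lambda$, or to $\lambda L(\lambda)$ with $L$ positive, nondecreasing and $\sup_\lambda L(2\lambda)/L(\lambda)<\infty$. If such an $L$ is regularly varying, then there is a compact Ricci limit space of essential dimension two with
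$$\cN(\lambda)\sim\lambda L(\lambda),\qquad\lambda\to\infty.$$
\end{thm}

Slowly varying corrections to Weyl's law were prescribed by Chitour, Prandi and Rizzi \cite{CPR} on singular manifolds of infinite volume, which are not $\RCD$ spaces.

\section{Preliminary results}\label{S1}

This section fixes the notation, lists the known results that we use, and recalls how eigenvalues are compared with packing numbers (Lemma \ref{pack}).

\subsection{Notations}
An $\RCD(K,N)$ space $(X,d,\m)$ always has $2\leq N<\infty$, a measure of full support, and more than one point. It is proper and geodesic. A closed manifold of dimension at most $N$ with $\Ric\geq K$ is such a space. We write $p_t(x,y)$ for the heat kernel. When $X$ is compact we set
$$
\cN(\lambda):=\#\{k\geq0:\lambda_k\leq\lambda\},\qquad
Z(t):=\sum_{k\geq0}e^{-t\lambda_k}=\int_Xp_t(x,x)\,d\m(x).
$$
We call $X$ \emph{normalized} if $1\leq\diam X\leq10$. Since \eqref{I1}, \eqref{I2} and \eqref{I3} are scale invariant, it suffices to prove them for normalized spaces with $K\leq0$.

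A set is $r$-separated if its distinct points are at distance at least $r$. For $E\subset X$, we let $P(E,r)$ be the largest cardinality of an $r$-separated subset of $E$, and $P(r):=P(X,r)$. Note that $E$ is covered by $P(E,r)$ open balls of radius $r$ centred in $E$.

The letters $c,C$ denote positive constants, and $f\asymp g$ means $cf\leq g\leq Cf$. In Sections \ref{S1} and \ref{S2} the constants depend only on $K$ and $N$.

\subsection{Known results}
We use the Bishop--Gromov inequality \cite{St} and the Poincar\'e inequality \cite{Ra}, together with the following facts.

\smallskip
\noindent(F1) The $\RCD(K,N)$ condition is stable under pointed measured Gromov--Hausdorff (pmGH) convergence. After normalization of the measures, every sequence of pointed $\RCD(K,N)$ spaces with diameters bounded away from zero has a convergent subsequence (see \cite{GMS} and \cite[Section 1]{BPS}).

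\smallskip
\noindent(F2) There is an integer $\ell\in[1,N]$, the \emph{essential dimension}, such that at $\m$-almost every point the only tangent space is the Euclidean space $\R^\ell$ \cite{BS}. If $\ell=1$, then $X$ is isometric to a line, a half-line, a segment or a circle \cite{KL}. If $X$ is compact, then $\liminf_{t\to0}t^{\ell/2}Z(t)>0$ \cite{AHT}.

\smallskip
\noindent(F3) For every $\delta>0$ there is $\eps=\eps(N,\delta)>0$ with the following property. If a pointed $\RCD(-\eps,N)$ space $(X,z)$ is $\eps$-close to $(\R^\ell,0)$ in the pmGH sense, then there are harmonic $C(N)$-Lipschitz functions $F_1,\dots,F_\ell$ on $B_5(z)$ such that
$$
\int_{B_5(z)}\big|\langle\nabla F_a,\nabla F_b\rangle-\delta_{ab}\big|\,d\m\leq\delta\,\m(B_5(z)),\qquad1\leq a,b\leq\ell.
$$
These are the splitting maps of Cheeger and Colding \cite{CC}. For the statement above, see \cite[Section 1.3]{BPS}.

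\smallskip
\noindent(F4) For $0<t\leq1$ one has $p_t(x,x)\leq C/\m(B_{\sqrt t}(x))$ \cite{JLZ}. The heat kernel is positive and continuous. Along a pmGH convergent sequence of $\RCD(K,N)$ spaces, $p_t(x_i,x_i)\to p_t(x,x)$ whenever $x_i\to x$ \cite[Section 3]{AHT}.

\smallskip
\noindent(F5) Serre's inequality \cite{Se} (see also \cite[Theorem 1.1]{Se2}): if $S$ is a smooth compactly supported field of positive semidefinite symmetric $2\times2$ matrices on $\R^2$, and $\Div S$ is its row-wise divergence, then
$$\int_{\R^2}\det S\leq C\,\|\Div S\|_{L^1}^2,$$
with an absolute constant $C$.

\subsection{Eigenvalues and packing numbers}
For manifolds, the next lemma goes back to Gromov \cite[Appendix C]{Gr}. We include the short proof.

\begin{lemma}\label{pack}
Let $X$ be a normalized $\RCD(K,N)$ space and let $E\subset X$ be a Borel set. Then
\begin{align}
P(E,s)&\leq C(r/s)^NP(E,r),&&0<s\leq r,\label{doub}\\
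P(s)&\geq c\,(r/s)P(r),&&0<s\leq r\leq1,\label{rev}\\
\int_Ep_{r^2}(x,x)\,d\m(x)&\leq C\,P(E,r),&&0<r\leq1.\label{heat}
\end{align}
Moreover $\lambda_1\asymp1$, and
\begin{equation}\label{eig}
\cN(\lambda)\asymp P(\lambda^{-1/2})\quad(\lambda\geq1),\qquad\qquad P(\lambda_k^{-1/2})\asymp k\quad(k\geq1).
\end{equation}
\end{lemma}

\begin{proof}
The estimate \eqref{doub} follows from the Bishop--Gromov inequality. In \eqref{rev} we may assume that $s\leq r/2$. From each point of an $r$-separated set, issue a minimizing geodesic of length $r/4$. These segments are at mutual distance at least $r/2$, and each of them contains an $s$-separated set of at least $r/(4s)$ points. This proves \eqref{rev}.

Next, cover $E$ by $P(E,r/2)$ balls $B$ of radius $r/2$. If $x\in B$ then $B\subset B_r(x)$, so that $\int_B\m(B_r(x))^{-1}d\m(x)\leq1$. Together with (F4) and \eqref{doub}, this gives \eqref{heat}. In particular $\cN(\lambda)\leq eZ(1/\lambda)\leq CP(\lambda^{-1/2})$ for $\lambda\geq1$.

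If the points $x_i$ are $r$-separated, the functions $(r/2-d(x_i,\cdot))_+$ vanish outside disjoint balls. By Bishop--Gromov, their Rayleigh quotients are at most $C_*r^{-2}$, with $C_*=C_*(K,N)$. Hence
$$\cN(C_*r^{-2})\geq P(r),\qquad r>0.$$
With \eqref{doub}, this gives the first part of \eqref{eig}. It also gives $\lambda_1\leq C_*$, while $\lambda_1\geq c$ by the Poincar\'e inequality. Taking $r^2=2C_*/\lambda_k$ we get $P(r)\leq k$, and so $P(\lambda_k^{-1/2})\leq Ck$. Finally $k\leq\cN(\max\{1,\lambda_k\})\leq CP(\lambda_k^{-1/2})$.
\end{proof}

\begin{rem}\label{classicalRCD}
Inserting \eqref{eig} in \eqref{rev} and \eqref{doub}, we recover \eqref{I1} and \eqref{I2}, with $\nu=N$, on every normalized $\RCD(K,N)$ space.
\end{rem}

\section{A universal inequality}\label{S2}

Here we prove Theorem \ref{main1}, in the form of an inequality between packing numbers at two scales (Proposition \ref{two}). We sort the points of $X$ according to the first scale at which they are the apex of a certain isosceles triangle. At that scale the space is at least two-dimensional (Lemma \ref{wide}), and below it the points can be counted as on a line (Lemma \ref{narrow}).

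\begin{defn}
A point $x$ of a metric space is \emph{$u$-wide} if there are points $y,y'$ with
$$d(x,y)=d(x,y')=u\qquad\text{and}\qquad d(y,y')=u/4.$$
\end{defn}

\subsection{Wide points}
In the next proof we push the Gram matrix of a splitting map forward to the plane and control its divergence. This device is known from the proofs that $\m$ is absolutely continuous in charts (see \cite{DMR,BPS}). Serre's inequality makes it quantitative.

\begin{lemma}\label{wide}
Let $X$ be a normalized $\RCD(K,N)$ space and let $x\in X$ be $u$-wide, with $u\leq1/10$. Then
$$P(B_u(x),s)\geq c\,(u/s)^2,\qquad0<s\leq u.$$
\end{lemma}

\begin{proof}
Suppose that no such constant exists. After rescaling, we obtain $\RCD(K,N)$ spaces $X_i$ of diameter at least $10$, points $x_i\in X_i$ which are $1$-wide, and numbers $s_i\in(0,1]$ such that
\begin{equation}\label{absurd}
s_i^2\,P(B_1(x_i),s_i)\to0.
\end{equation}
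By (F1) we may assume that $(X_i,x_i)$ converges to $(Y,y)$. The point $y$ is $1$-wide, and $Y$ contains a point at distance $5$ from $y$. If $Y$ were one of the one-dimensional spaces listed in (F2), two distinct points at distance $1$ from $y$ would be at distance $2$ from each other. Hence the essential dimension $\ell$ of $Y$ is at least $2$.

Let $\delta=\delta(N)>0$ be small and let $\eps\leq1$ be given by (F3). Choose $z\in B_{1/2}(y)$ with tangent space $\R^\ell$, and points $z_i\to z$. There is $\sigma\in(0,1/10)$ such that, for all large $i$, the space $(X_i,d/\sigma,z_i)$ with its normalized measure satisfies the hypotheses of (F3). We work in this space for a moment, with $\m(B_1(z_i))=1$. Put
$$F:=(F_1,F_2):B_5(z_i)\to\R^2,\qquad\Gamma:=\big(\langle\nabla F_a,\nabla F_b\rangle\big)_{a,b=1,2}.$$
By the Chebyshev and Bishop--Gromov inequalities, if $\delta(N)$ is small enough then the set
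$$G:=\{x\in B_1(z_i):\Gamma(x)\geq\tfrac12\,{\rm Id}\}$$
has measure at least $1/2$.

Let $0\leq\chi\leq1$ be a $1$-Lipschitz function, equal to $1$ on $B_1(z_i)$ and to $0$ outside $B_2(z_i)$. Consider the compactly supported measures on $\R^2$
$$S:=F_*(\chi\,\Gamma\,\m),\qquad\mu:=F_*(\m|_G).$$
Then $S\geq\frac12\mu\,{\rm Id}$. For $\varphi\in C_c^1(\R^2)$, the chain rule and the harmonicity of $F_a$ give
$$
\sum_b\int\partial_b\varphi\,dS_{ab}
=\int\chi\,\langle\nabla F_a,\nabla(\varphi\circ F)\rangle\,d\m
=-\int(\varphi\circ F)\,\langle\nabla F_a,\nabla\chi\rangle\,d\m.
$$
Thus $\Div S$ is a measure of total variation at most $C(N)$. Let $S'$ and $\mu'$ be the convolutions of $S$ and $\mu$ with the same mollifier. By (F5),
$$\int(\mu')^2\leq4\int\det S'\leq C(N).$$
It follows that $\mu$ has a density whose norm in $L^2(\R^2)$ is at most $C(N)$.

For any $s>0$, the set $F(G)$ is contained in a union $U$ of $P(B_1(z_i),s)$ discs of radius $C(N)s$. By the Cauchy--Schwarz inequality,
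$$\tfrac12\leq\mu(U)\leq C(N)\big(s^2P(B_1(z_i),s)\big)^{1/2}.$$
In the original metric of $X_i$, this says that $s^2P(B_\sigma(z_i),s)\geq c(N)\sigma^2$ for all $s>0$ and all large $i$. Since $B_\sigma(z_i)\subset B_1(x_i)$, we have contradicted \eqref{absurd}.
\end{proof}

\subsection{Narrow points}
The second lemma involves no curvature condition.

\begin{lemma}\label{narrow}
Let $x,x',z$ be points of a geodesic space. Put $t:=d(x,x')$ and $R:=d(x,z)$, and assume that $0<t<R/8$. If $x$ is not $u$-wide for any $u\in[t/4,R]$, then
$$|d(z,x)-d(z,x')|\geq t/2.$$
\end{lemma}

\begin{proof}
Let $\gamma:[0,R]\to X$ be a unit speed minimizing geodesic from $x$ to $z$, and let $\gamma'$ be a minimizing geodesic from $x'$ to $z$. If $\gamma'$ contains a point $y$ with $d(x,y)\leq t/4$, then
$$d(x',z)=d(x',y)+d(y,z)\geq\tfrac34t+R-\tfrac14t=R+t/2,$$
and we are done.

Otherwise, follow $\gamma'$ from $x'$ up to the first point $y_1$ with $d(x,y_1)=R$. On this arc we have $d(x,y)\in[t/4,R]$, and the function
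$$\Theta(y):=\frac{d\big(y,\gamma(d(x,y))\big)}{d(x,y)}$$
is continuous. By hypothesis it never takes the value $1/4$. At the end of the arc,
$$d(y_1,z)=d(x',z)-d(x',y_1)\leq(R+t)-(R-t)=2t<R/4,$$
so that $\Theta(y_1)<1/4$. Hence $\Theta(x')<1/4$, which means that $d(x',\gamma(t))<t/4$. Therefore $d(x',z)<t/4+(R-t)<R-t/2$.
\end{proof}

\subsection{Packing at two scales}

\begin{prop}\label{two}
On a normalized $\RCD(K,N)$ space,
\begin{equation}\label{twoeq}
P(r)\leq\frac Cr+C\,\frac{s^2}{r^2}\,P(s),\qquad0<s\leq r\leq1.
\end{equation}
\end{prop}

\begin{proof}
If $r>1/10$ then $P(r)\leq C$. If $s>r/8$ then $P(r)\leq P(s)\leq64(s/r)^2P(s)$. So assume that $8s\leq r\leq1/10$.

Let $E$ be an $r$-separated set with $P(r)$ elements. For $x\in E$, let $\rho(x)$ be the least $u\in[r/4,1/10]$ such that $x$ is $u$-wide, and put $\rho(x):=1/10$ if there is no such $u$. (The set of such $u$ is closed, because $X$ is compact.) With $u_i:=2^{-i}/10$, we partition $E$ into the sets
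$$E_i:=\{x\in E:u_i\leq\rho(x)<2u_i\},\qquad i\geq0.$$
The set $E_i$ is empty unless $u_i>r/8$, and we consider only such indices.

Let $B$ be a ball of radius $u_i/100$, and choose a point $z$ at distance $u_i/2$ from its centre. If $x\neq x'$ belong to $E_i\cap B$, then $t=d(x,x')$ and $R=d(x,z)$ satisfy
$$r\leq t<u_i/50<R/8\qquad\text{and}\qquad R<u_i\leq\rho(x).$$
By Lemma \ref{narrow}, the function $d(z,\cdot)$ maps $E_i\cap B$ injectively onto an $r/2$-separated subset of an interval of length $u_i/50$. Hence $\#(E_i\cap B)\leq1+u_i/(25r)\leq9u_i/r$. Using \eqref{doub}, we get
\begin{equation}\label{Ei}
\#E_i\leq\frac{9u_i}r\,P(E_i,u_i/100)\leq C\,\frac{u_i}r\,P(E_i,10u_i).
\end{equation}
For $i=0$ this gives $\#E_0\leq C/r$.

If $i\geq1$, every $x\in E_i$ is $\rho(x)$-wide. As $x$ runs over a $10u_i$-separated subset of $E_i$, the balls $B_{\rho(x)}(x)$ are at mutual distance at least $6u_i>s$. By Lemma \ref{wide}, each of them contains an $s$-separated set of at least $c(u_i/s)^2$ points. Thus $P(E_i,10u_i)\leq C(s/u_i)^2P(s)$, and \eqref{Ei} yields
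$$
\sum_{i\geq1}\#E_i\leq C\,\frac{s^2P(s)}r\sum_{u_i>r/8}\frac1{u_i}\leq16\,C\,\frac{s^2P(s)}{r^2}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $X$ be normalized, so that $\lambda_1\asymp1$. If $\lambda_j<1$, then $j\leq C$ by \eqref{eig}, and $\lambda_j\geq\lambda_1\geq cj^2\lambda_1$. Otherwise we apply \eqref{twoeq} with $r=\lambda_j^{-1/2}$ and $s=\lambda_k^{-1/2}$. By \eqref{eig},
$$j\leq C\sqrt{\lambda_j}+C\,k\,\frac{\lambda_j}{\lambda_k}.$$
One of the two terms on the right is at least $j/2$, and \eqref{I3} follows.
\end{proof}

\begin{rem}
Proposition \ref{two} is not a consequence of volume doubling and the Poincar\'e inequality. The spaces of Laakso \cite{La} have both properties, and satisfy $P(r)\asymp r^{-Q}$ with any prescribed $Q\in(1,2)$.
\end{rem}

\section{Metrics with prescribed spectrum}\label{S3}

We now turn to Theorem \ref{main2}. An admissible sequence is encoded in a monotone function, from which we obtain a smooth warping function (Lemma \ref{H}). This function defines metrics of positive Ricci curvature on a sphere (Proposition \ref{ric}), whose packing numbers can be computed (Proposition \ref{count}).

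The metrics are doubly warped products of the type used by Wei \cite{Wei}, Pan and Wei \cite{PW} and Pan \cite{Pan}, and the function $\phi_\tau$ below is taken from these works. Warping functions whose exponent varies with the scale also appear in \cite{Pan2}.

Throughout this section $C_0\geq1$ and $\nu\geq2$ are fixed, and all constants depend only on them. We put
$$A:=\nu+2,\qquad n:=\lceil4(A+2)^2\rceil,\qquad q:=n-2.$$

\subsection{Profiles}

\begin{defn}
A \emph{profile} is a nonincreasing function $\psi:(0,1]\to[1,\infty)$ such that $\psi(1)=1$ and $\psi(s)\leq C_0(r/s)^\nu\psi(r)$ for $0<s\leq r\leq1$.
\end{defn}

\begin{lemma}\label{H}
For every profile $\psi$ there is a smooth function $H:(0,\infty)\to(0,\infty)$ such that
\begin{equation}\label{H1}
\frac12\leq-\frac{xH'(x)}{H(x)}\leq A,\qquad\frac{x^2H''(x)}{H(x)}\leq A(A+1),
\end{equation}
\begin{equation}\label{H2}
H(1)\asymp1,\qquad\int_u^2H\asymp\psi(u)\quad(0<u\leq1).
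\end{equation}
If $\psi$ is regularly varying at $0$ with index $-\kappa$, then there is also $c_\psi>0$ such that
\begin{equation}\label{H3}
\frac1{\psi(u)}\int_u^\infty H\to c_\psi,\qquad\frac{uH(u)}{\psi(u)}\to\kappa\,c_\psi,\qquad u\to0.
\end{equation}
\end{lemma}

\begin{proof}
Put $\Psi(t):=\psi(e^{-t})$ for $t\geq0$ and $\Psi(t):=0$ for $t<0$. This function is nondecreasing, and
\begin{equation}\label{dom}
\Psi(t-v)\leq C_0\max\{1,e^{-\nu v}\}\,\Psi(t),\qquad t\geq0,\ v\in\R.
\end{equation}
With $B:=\nu+1$, let
$$w(v):=\big(e^{v/2}+e^{-Bv}\big)^{-1}.$$
We have $-\frac12w\leq w'\leq Bw$, and all the derivatives of $w$ are $O(w)$. Since $\log w$ is concave, $w''\leq(w')^2/w\leq B^2w$. The function $\max\{1,e^{-\nu v}\}\,w(v)$ is integrable. We can therefore define the smooth positive function
$$b:=w*d\Psi=w'*\Psi=(w*\Psi)'.$$
As $d\Psi$ is a positive measure, $-\frac12b\leq b'\leq Bb$ and $b''\leq B^2b$. Set $H(x):=b(-\log x)/x$. Then
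$$-\frac{xH'}H=1+\frac{b'}b,\qquad\frac{x^2H''}H=\frac{b''}b+3\frac{b'}b+2,$$
which gives \eqref{H1}, since $A=B+1$.

Next, $\int_u^\infty H=(w*\Psi)(-\log u)$. For $t\geq0$ we have $(w*\Psi)(t)\asymp\Psi(t)$: the upper bound follows from \eqref{dom}, and the lower bound from the monotonicity of $\Psi$. Since $d\Psi$ has an atom of mass at least $1$ at the origin,
$$w(0)\leq b(0)\leq B\,(w*\Psi)(0),$$
so that $H(1)\asymp1$. Thus $\int_1^2H\geq c$ by \eqref{H1}, while $\int_2^\infty H\leq C$, and \eqref{H2} follows.

Finally, suppose that $\Psi(t-v)/\Psi(t)\to e^{-\kappa v}$ as $t\to\infty$. By \eqref{dom} we may apply dominated convergence to $w*\Psi$ and to $w'*\Psi$. This gives \eqref{H3} with $c_\psi=\int w(v)e^{-\kappa v}dv$.
\end{proof}

\subsection{Doubly warped spheres}
For $\tau\geq0$, let $\phi_\tau(y):=y(1+\tau^2y^2)^{-1/4}$. With $\sigma=\tau^2y^2/(1+\tau^2y^2)$, one finds for $y>0$
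\begin{equation}\label{phi}
\frac{y\phi_\tau'}{\phi_\tau}=1-\frac\sigma2\in\Big[\frac12,1\Big],\qquad
-\frac{\phi_\tau''}{\phi_\tau}=\frac{\sigma(6-5\sigma)}{4y^2}\geq\frac{\tau^2}{4(1+\tau^2y^2)}.
\end{equation}

Fix a profile $\psi$, the function $H$ of Lemma \ref{H}, and two parameters $\eta,\delta\in(0,1]$. Define $\tau$ by $1+\tau^2=\eta^{-4}$, so that
\begin{equation}\label{eta}
\eta y\leq\phi_\tau(y)\leq\eta,\qquad0\leq y\leq1.
\end{equation}
For $r\in[0,\pi/2]$ we write $x=\sin r$, $y=\cos r$ and $\varrho=(x^2+\delta^2)^{1/2}$, and we set
$$
f(r):=\phi_{1/\delta}(x)=\frac{\sqrt\delta\,x}{\sqrt\varrho},\qquad
h(r):=\phi_\tau(y)\,\frac{H(\varrho)}{H(\sqrt{1+\delta^2})}.
$$
The function $h$ is decreasing, and $f\leq\sqrt\delta$. On $(0,\pi/2)\times S^1\times S^q$, consider the metric
$$g=dr^2+h(r)^2d\theta^2+f(r)^2g_{S^q}.$$
At $r=0$, the function $f$ is odd with $f'=1$, and $h$ is even and positive. At $r=\pi/2$, the function $h$ is odd with $h'=-1$, and $f$ is even and positive. Hence $g$ extends to a smooth metric on $S^n$. We call this manifold $M(\psi,\eta,\delta)$. Every point is within $\pi/2$ of the sphere $\{r=\pi/2\}$, whose radius is at most $1$. So the diameter lies in $[\pi/2,2\pi]$, and the manifold is normalized.

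\begin{prop}\label{ric}
The manifold $M(\psi,\eta,\delta)$ has $\Ric\geq1/8$.
\end{prop}

\begin{proof}
By continuity, it suffices to work on $0<r<\pi/2$. There the eigenvalues of the Ricci tensor are
$$
-\frac{h''}h-q\frac{f''}f,\qquad-\frac{h''}h-q\frac{f'h'}{fh},\qquad
-\frac{f''}f-\frac{f'h'}{fh}+(q-1)\frac{1-f'^2}{f^2}.
$$
From \eqref{phi} and $x\leq\varrho$ we get
$$
0\leq f'\leq1,\qquad\frac{f'}f\geq\frac y{2x},\qquad-\frac{f''}f\geq\frac{y^2}{4\varrho^2}+\frac12\geq\frac1{4\varrho^2}.
$$
Up to a constant factor, $h=h_0h_1$ with $h_0=\phi_\tau(y)$ and $h_1=H(\varrho)$. By \eqref{phi},
$$\frac x{2y}\leq-\frac{h_0'}{h_0}\leq\frac xy,\qquad h_0''\leq0.$$
We have $\varrho'=xy/\varrho\in[0,1]$ and $\varrho''=(y^2-x^2)/\varrho-x^2y^2/\varrho^3\geq-1/\varrho$. So \eqref{H1} gives
$$
\frac{xy}{2\varrho^2}\leq-\frac{h_1'}{h_1}\leq\frac{Axy}{\varrho^2},\qquad
\frac{h_1''}{h_1}\leq\frac{A(A+1)+A}{\varrho^2}.
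$$
Consequently,
$$
\frac{h''}h=\frac{h_0''}{h_0}+2\frac{h_0'h_1'}{h_0h_1}+\frac{h_1''}{h_1}\leq\frac{A^2+4A}{\varrho^2},\qquad
-\frac{f'h'}{fh}\geq\frac14+\frac{y^2}{4\varrho^2}\geq\frac1{4\varrho^2}.
$$
Since $q\geq4(A^2+4A)+1$, all three eigenvalues are at least $1/(4\varrho^2)\geq1/8$.
\end{proof}

\begin{prop}\label{count}
On $M(\psi,\eta,\delta)$ we have
\begin{equation}\label{counteq}
P(u)\asymp\frac1u+\frac{\eta\,\psi(u)}{u^2}
\end{equation}
for $\sqrt\delta\leq u\leq1$.
\end{prop}

\begin{proof}
Let $J$ be the set of integers $i\geq1$ with $iu<\pi/2$. We first show that
$$P(u)\asymp\Sigma:=\sum_{i\in J}\Big(1+\frac{h(iu)}u\Big).$$
Every point is within $u$ of a level set $\{r=iu\}$ with $i\in J$. This level set is the product of a circle of length $2\pi h(iu)$ and a sphere of radius at most $\sqrt\delta\leq u$. So the manifold is covered by at most $2\pi\Sigma$ balls of radius $6u$, and $P(u)\leq C\Sigma$ by \eqref{doub}.

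Conversely, let $i\in J$. A curve of length less than $u$ which starts on $\{r=(i-1)u\}$ stays in the region where $h\geq h(iu)$, so $\theta$ varies along it by less than $u/h(iu)$. This level set therefore contains a $u$-separated set of $\max\{1,\lfloor2\pi h(iu)/u\rfloor\}$ points. Different level sets are at distance at least $u$, and so $P(u)\geq c\Sigma$.

Since $h$ is decreasing,
$$\int_u^{\pi/2}h\leq u\sum_{i\in J}h(iu)\leq uh(u)+\int_u^{\pi/2}h.$$
For $r\geq u$ we have $r\geq\delta$, hence $\varrho\asymp r$. By \eqref{H1}, \eqref{H2} and \eqref{eta}, it follows that
$$c\,\eta H(r)\cos r\leq h(r)\leq C\eta H(r),\qquad u\leq r\leq\pi/2.$$
As $H$ is decreasing and $u\leq1$, we have $\int_u^2H\leq2\int_u^{3/2}H$. Thus $\int_u^{\pi/2}h\asymp\eta\int_u^2H\asymp\eta\psi(u)$. Also $uh(u)\leq C\eta\int_u^{2u}H\leq C\eta\psi(u)$. Since $\#J\asymp1/u$, we obtain \eqref{counteq}.
\end{proof}

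We now let $\delta$ tend to $0$. Put
$$h_*(r):=\phi_\tau(\cos r)\,H(\sin r)/H(1).$$
The metric $dr^2+h_*^2d\theta^2$, for $0<r\leq\pi/2$, is a smooth metric on an open disc with centre $r=\pi/2$. Let $X(\psi,\eta)$ be its completion, with the measure $\m=(\sin r)^{q/2}h_*\,dr\,d\theta$.

\begin{lemma}\label{limit}
As $\delta\to0$, the manifolds $M(\psi,\eta,\delta)$, with suitable multiples of their volume measures, converge to $X(\psi,\eta)$ in the measured Gromov--Hausdorff sense. In particular, $X(\psi,\eta)$ is a normalized Ricci limit space of essential dimension two, it is $\RCD(0,n)$, and it satisfies \eqref{counteq} for all $0<u\leq1$.
\end{lemma}

\begin{proof}
Forgetting the factor $S^q$ changes distances by at most $\pi\sqrt\delta$. So it suffices to compare the surfaces $dr^2+h^2d\theta^2$ and $dr^2+h_*^2d\theta^2$. Both $h$ and $h_*$ are decreasing, so the map $(r,\theta)\mapsto(\max\{r,\eps\},\theta)$ does not increase lengths. In each surface, the set $\{r\geq\eps\}$ is therefore $\eps$-dense, and its intrinsic distance is the restriction of the ambient one. On this set $h/h_*\to1$ uniformly. This proves the convergence of the metric spaces.

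Up to a constant, the volume density in the coordinates $(r,\theta)$ is $x^q\varrho^{-q/2}h$. It converges pointwise to $x^{q/2}h_*$. By \eqref{H1} it is at most $C\varrho^{q/2-A}$, which is bounded. So the measures converge as well. The other assertions follow from (F1), Propositions \ref{ric} and \ref{count}, and \eqref{doub}.
\end{proof}

\subsection{Realization of admissible sequences}

\begin{lemma}\label{seq}
Let $(a_k)$ be $(C_0,\nu)$-admissible with $a_1=1$. Put $r_k:=a_k^{-1/2}$ and
$$\omega(r):=\inf\{k/a_k:r_k\leq r\},\qquad0<r\leq1.$$
Then $\omega$ is nonincreasing, $\omega(1)\leq1$, and $\omega(s)\leq2C_0^{\nu/2}(r/s)^\nu\omega(r)$ for $s\leq r$. Moreover,
\begin{equation}\label{seqeq}
j\asymp\frac1{r_j}+\frac{\omega(r_j)}{r_j^2},\qquad j\geq1.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{I2} we have $r_k\to0$, so $\omega$ is well defined. The first two properties are clear. Suppose that $r_k\leq r$ and $s\leq r$, and let $k':=k\lceil(C_0r^2/s^2)^{\nu/2}\rceil$. By \eqref{I2}, $a_{k'}\geq(r/s)^2a_k\geq s^{-2}$. Hence
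$$\omega(s)\leq k'/a_{k'}\leq2C_0^{\nu/2}(r/s)^\nu\,k/a_k,$$
and the third property follows by taking the infimum over $k$.

We have $\omega(r_j)/r_j^2\leq j$ by definition, and $1/r_j\leq\sqrt{C_0}\,j$ by \eqref{I1}. For the opposite inequality in \eqref{seqeq}, let $k$ be such that $r_k\leq r_j$. If $k\geq j$, then \eqref{I3} gives
$$j\leq\frac{\sqrt{C_0}}{r_j}+\frac{C_0}{r_j^2}\,\frac k{a_k}.$$
If $k<j$, then $a_k=a_j$, and \eqref{I2} gives $j\leq C_0^{\nu/2}k=C_0^{\nu/2}r_j^{-2}k/a_k$. We conclude by taking the infimum over $k$ again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Multiplying the terms of a sequence by factors in $[C_1^{-1},C_1]$ multiplies the constants in \eqref{I1}, \eqref{I2} and \eqref{I3} by at most $C_1^2$. So each of (ii) and (iii) implies (i), by Theorem \ref{main1} and Remark \ref{classicalRCD}.

Assume (i). By scaling we may suppose that $a_1=1$, and we use the notation of Lemma \ref{seq}. Given $m$, put
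$$\omega_m:=\max\{\omega,r_m\},\qquad\eta:=\omega_m(1),\qquad\psi:=\omega_m/\eta,\qquad\delta:=r_m^2.$$
Then $\eta,\delta\in(0,1]$, and $\psi$ is a profile with $2C_0^{\nu/2}$ in place of $C_0$. This change does not affect $n$. The sphere $M(\psi,\eta,\delta)$ has positive Ricci curvature by Proposition \ref{ric}.

For $j\leq m$ we have $\sqrt\delta\leq r_j\leq1$ and $r_m/r_j^2\leq1/r_j$. Hence \eqref{counteq}, \eqref{seqeq} and \eqref{eig} give
$$P(r_j)\asymp j\asymp P(\lambda_j^{-1/2}).$$
Both radii are bounded above by a constant. By \eqref{doub} and \eqref{rev}, they are therefore comparable. This means that $\lambda_j\asymp a_j$ for $j\leq m$, with constants independent of $m$, which is (ii).

If $\omega(1)>0$, the same argument applies for all $j$ to the space $X(\psi,\eta)$ with $\eta=\omega(1)$ and $\psi=\omega/\eta$, by Lemma \ref{limit}. If $\omega(1)=0$, then $\omega$ vanishes identically by Lemma \ref{seq}. In this case $a_j\asymp j^2$ by \eqref{seqeq}, and we take a circle. This proves (iii).
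\end{proof}

\begin{rem}
The theorem also applies to finite sequences. If $0<a_1\leq\dots\leq a_m$ satisfy \eqref{I1}, \eqref{I2} and \eqref{I3} with constant $C_0$, then setting $a_k:=(k/m)^{2/\nu}a_m$ for $k>m$ gives a $(C_0,\nu)$-admissible sequence.
\end{rem}

\section{Applications to Weyl's law}\label{S4}

It remains to prove Theorem \ref{main3}. Its first part (Proposition \ref{orders}) follows quickly from the packing estimates. For its second part (Proposition \ref{exact}) we compute the heat trace of $X(\psi,1)$ and apply Karamata's theorem. This is the route followed in \cite{DHPW} for pure powers, and we replace the exact dilations available there by a blow-up. Constants may now depend on the space.

\begin{prop}\label{orders}
On a compact $\RCD(K,N)$ space we have, for $\lambda\geq1$, either $\cN(\lambda)\asymp\sqrt\lambda$ or $\cN(\lambda)\asymp\lambda L(\lambda)$, where $L$ is positive, nondecreasing and satisfies $L(2\lambda)\leq CL(\lambda)$. All these orders of growth occur on Ricci limit spaces.
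\end{prop}

\begin{proof}
We may assume that $X$ is normalized. If $\liminf_{s\to0}s^2P(s)=0$, then \eqref{twoeq} and \eqref{rev} give $P(r)\asymp1/r$, and so $\cN(\lambda)\asymp\sqrt\lambda$.

Otherwise $s^2P(s)\geq c$ on $(0,1]$, and \eqref{twoeq} gives $r^2P(r)\leq Cs^2P(s)$ for $s\leq r\leq1$. By \eqref{eig}, the nondecreasing function
$$L(\lambda):=\sup_{1\leq\mu\leq\lambda}\cN(\mu)/\mu$$
is then comparable to $\cN(\lambda)/\lambda$. It satisfies $L(2\lambda)\leq CL(\lambda)$ by \eqref{doub}.

Conversely, a circle has $\cN(\lambda)\asymp\sqrt\lambda$. Given $L$, the function $\psi(u):=L(u^{-2})/L(1)$ is a profile for suitable $C_0$ and $\nu$. By Lemma \ref{limit} and \eqref{eig}, the space $X(\psi,1)$ has $\cN(\lambda)\asymp\lambda L(\lambda)$.
\end{proof}

\begin{prop}\label{exact}
Let $L:[1,\infty)\to(0,\infty)$ be nondecreasing and regularly varying. Then there is a compact Ricci limit space of essential dimension two with $\cN(\lambda)\sim\lambda L(\lambda)$.
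\end{prop}

\begin{proof}
Let $\kappa/2\geq0$ be the index of $L$. By Karamata's Tauberian theorem \cite[Section 1.7]{BGT}, a space with $Z(t)\sim c\,t^{-1}L(1/t)$ for some $c>0$ has $\cN(\lambda)\sim c'\lambda L(\lambda)$ for some $c'>0$. A rescaling of the distance then gives $c'=1$. So it suffices to find a space with such a heat trace.

If $L$ is bounded, we take the round $2$-sphere. Otherwise we take $X=X(\psi,1)$ with $\psi(u)=L(u^{-2})/L(1)$. Here $h_*(r)=\cos r\,H(\sin r)/H(1)$, and \eqref{H3} gives, as $u\to0$,
\begin{equation}\label{I}
I(u):=\int_u^{\pi/2}h_*\sim\frac{c_\psi}{H(1)}\,\psi(u),\qquad\frac{uh_*(u)}{I(u)}\to\kappa.
\end{equation}
We must show that $u^2Z(u^2)/I(u)$ has a finite positive limit. By rotational symmetry, the quantity
$$\Phi_u(r):=u^2(\sin r)^{q/2}\,p_{u^2}(z,z),\qquad z=(r,\theta),$$
does not depend on $\theta$, and
\begin{equation}\label{Z}
u^2Z(u^2)=2\pi\int_0^{\pi/2}\Phi_uh_*\,dr.
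\end{equation}

Suppose that $u_i\to0$ and $r_i/u_i\to\infty$. Divide the distance of $X$ by $u_i$ and the measure by $u_i^2(\sin r_i)^{q/2}$, and take $(r_i,0)$ as base point. These spaces converge to the Euclidean plane with its Lebesgue measure. This is clear if $r_i$ stays away from $0$, since the surface is smooth there. If $r_i\to0$, it holds because $h_*(r_i)/u_i\to\infty$, while $h_*(r)/h_*(r_i)$ and $\sin r/\sin r_i$ tend to $1$ for $|r-r_i|=O(u_i)$, by \eqref{H1}. Thus $\Phi_{u_i}(r_i)\to1/(4\pi)$ by (F4). In other words,
\begin{equation}\label{far}
\lim_{R\to\infty}\ \limsup_{u\to0}\ \sup_{r\geq Ru}\Big|\Phi_u(r)-\frac1{4\pi}\Big|=0.
\end{equation}

Assume first that $\kappa=0$. For $R\geq1$, the set $\{r\leq Ru\}$ lies within distance $Ru$ of the circle $\{r=u\}$, which has length $2\pi h_*(u)$. By \eqref{heat}, \eqref{doub} and \eqref{I},
$$\int_0^{Ru}\Phi_uh_*\,dr\leq C_R\,uh_*(u)=o(I(u)).$$
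Since $I(Ru)\sim I(u)$, we deduce from \eqref{Z} and \eqref{far} that $u^2Z(u^2)/I(u)\to1/2$.

Assume now that $\kappa>0$. By \eqref{I}, the function $h_*$ is regularly varying at $0$ with index $-a$, where $a:=1+\kappa$. In the coordinates $\xi=r/u$ and $v=\theta h_*(u)/u$, the space $(X,d/u,u^{-2-q/2}\m)$ has the metric and the measure
$$
d\xi^2+\Big(\frac{h_*(u\xi)}{h_*(u)}\Big)^2dv^2,\qquad
\Big(\frac{\sin u\xi}u\Big)^{q/2}\,\frac{h_*(u\xi)}{h_*(u)}\,d\xi\,dv.
$$
As $u\to0$, the period of $v$ tends to infinity, and $h_*(u\xi)/h_*(u)\to\xi^{-a}$ locally uniformly on $(0,\infty)$. The densities are uniformly bounded for bounded $\xi$, by \eqref{H1} and $q/2\geq A$. Arguing with the sets $\{\xi\geq\eps\}$ as in Lemma \ref{limit}, we see that these spaces, pointed at $(1,0)$, converge to the Grushin half-plane. This is the completion of $d\xi^2+\xi^{-2a}dv^2$, with the measure $\xi^{q/2-a}d\xi\,dv$.

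Let $Q(\xi)>0$ be the diagonal value, at time $1$ and at the point $(\xi,0)$, of the heat kernel of the limit. By (F4), the corresponding values for the rescaled spaces converge to $Q$ uniformly for bounded $\xi$. Hence, for every $R$,
$$
\frac1{uh_*(u)}\int_0^{Ru}\Phi_uh_*\,dr\to\int_0^RQ(\xi)\,\xi^{q/2-a}\,d\xi.
$$
On the other hand, \eqref{far} gives for large $R$
$$
\limsup_{u\to0}\frac1{I(u)}\int_{Ru}^{\pi/2}\Phi_uh_*\,dr\leq\lim_{u\to0}\frac{I(Ru)}{I(u)}=R^{-\kappa}.
$$
One fixed value of $R$ shows that $u^2Z(u^2)/I(u)$ stays bounded. Letting $R\to\infty$ and using \eqref{I}, we obtain
$$
\lim_{u\to0}\frac{u^2Z(u^2)}{I(u)}=2\pi\kappa\int_0^\infty Q(\xi)\,\xi^{q/2-a}\,d\xi\in(0,\infty).\qedhere
$$
\end{proof}

We end with the complete list of power-logarithmic Weyl laws in each essential dimension. In essential dimension one, only the classical law occurs \cite{IKY}.

\begin{cor}
Let $\ell\geq2$ be an integer, and let $\alpha>0$ and $\beta\in\R$. There is a compact $\RCD(K,N)$ space of essential dimension $\ell$, for some $K$ and $N$, with
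$$\cN(\lambda)\sim\lambda^\alpha(\log\lambda)^\beta$$
if and only if $\alpha>\ell/2$, or $\alpha=\ell/2$ and $\beta\geq0$. The space can then be chosen to be a Ricci limit.
\end{cor}

\begin{proof}
By Karamata's theorem, the stated law is equivalent to $Z(t)\sim\Gamma(1+\alpha)\,t^{-\alpha}|\log t|^\beta$. The condition is thus necessary by (F2).

If the condition holds, then $\lambda^{\alpha-\ell/2}(\log\lambda)^\beta$ coincides for large $\lambda$ with a function $L$ as in Proposition \ref{exact}. We multiply the resulting space by a flat torus of dimension $\ell-2$. The product is a Ricci limit space of essential dimension $\ell$, and its heat trace is the product of the two heat traces. A rescaling gives the required constant.
\end{proof}

\end{document}
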